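\documentclass[12pt,reqno]{amsart}
\usepackage{times, amssymb, amsthm, amsmath}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem*{BigThm}{Theorem A}
\newtheorem*{MainLem}{Lemma B}
\numberwithin{equation}{section}

\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\epsilon}

\begin{document}

\title{Patterns of quadratic residues beyond the Weil range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weil's bound implies that all patterns of $k$ consecutive Legendre symbols modulo $p$ occur with the expected frequency for $k$ up to about $\frac12\log_2 p$. We extend this range to about $\frac23\log_2 p$ for almost all primes $p$. The proof uses Kodaira vanishing for Vojta's divisors to show that an enormous power of each large exceptional prime divides one of two fixed nonzero integers.
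\end{abstract}

\maketitle

\section{Introduction}

Given an odd prime $p$ and a pattern of signs $\e=(\e_1,\dots,\e_k)\in\{\pm1\}^k$, let
\[
n_p(\e):=\#\Big\{x\in\F_p:\ \leg{x+i}{p}=\e_i \ \text{ for } 1\le i\le k\Big\}.
\]
One expects $n_p(\e)$ to be close to $p/2^k$. This was proved by Aladov \cite{Al} for $k=2$, by Jacobsthal \cite{Ja} for $k=3$, and by Davenport \cite{Da1,Da2} for each fixed $k$. Weil's theorem \cite{We} gives an estimate which is uniform in the length of the pattern:
\begin{equation}\tag{$*$}\label{eq:Weil}
n_p(\e)=\frac{p}{2^k}+O(k\sqrt p).
\end{equation}
(See Peralta \cite{Pe} for an explicit version, and \cite{BT} for recent work on $k=4$ and $k=5$.) Consequently, for any fixed $\eta>0$,
\begin{equation}\tag{$\dag$}\label{eq:Half}
n_p(\e)\sim\frac p{2^k}\qquad\text{whenever } k\le\Big(\frac12-\eta\Big)\log_2p .
\end{equation}

This is unlikely to be the whole truth. Some pattern must be absent once $k>\log_2p$, but the analogy with coin tossing suggests that \eqref{eq:Half} holds with $1$ in place of $\frac12$. Long runs of residues are known to exist for special primes: Graham and Ringrose \cite{GR} showed that the least nonresidue is $\gg\log p\log\log\log p$ infinitely often. For a typical prime, however, we know of no improvement to the constant $\frac12$, even if one only asks for a single run of $k$ consecutive residues. The obstacle is that the error in \eqref{eq:Weil} is an average of about $2^k$ complete character sums, each of which should really have size about $\sqrt p$. To go further one must find cancellation between different sums.

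In this note we obtain such cancellation for almost all primes, and for all patterns at once.

\begin{BigThm}
Fix $0<\eta<\frac23$. For all but $O_\eta(X^{1-\eta})$ primes $p\le X$, we have
\[
n_p(\e)=\big(1+O(p^{-\eta/3})\big)\frac p{2^k}
\]
for every $k\le(\frac23-\eta)\log_2p$ and every $\e\in\{\pm1\}^k$. For all but $O(X/\log^2X)$ primes $p\le X$, the same holds with relative error $O\big((\log p)^{-1/2}\big)$ for every $k\le\frac23\log_2p-3\log_2\log p$.
\end{BigThm}

\noindent
In particular, almost every prime $p$ has $(\frac23-o(1))\log_2p$ consecutive quadratic residues, and as many consecutive nonresidues. The theorem is unconditional. It stops short of the conjectured constant $1$, and it says nothing about any individual prime.

Our argument takes place on the square $C\times C$ of the curve $y_i^2=x+i$ $(1\le i\le k)$, where $n_p(\e)$ is essentially the intersection number of the diagonal with a twisted graph of Frobenius. We use the divisors introduced by Vojta \cite{Vo} in his work on the Mordell conjecture; their sections resemble the auxiliary functions of the Stepanov--Bombieri method \cite{Bo}. In characteristic zero these divisors have no higher cohomology. If some pattern is too rare or too common modulo $p$, then one of them has negative degree on a twisted graph of Frobenius, and this forces it to have many extra sections modulo $p$. We play these off against the size of an integer determinant. The principle of comparing Frobenius phenomena at many primes with a height goes back to D.~V.~and G.~V.~Chudnovsky \cite{CC}; see also Bost \cite{Bost}.

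The outcome is most naturally stated by fixing the length of the pattern and letting the prime vary. Set
\[
\E(k,\delta):=\Big\{\text{odd primes } p:\ \Big|n_p(\e)-\frac p{2^k}\Big|>\frac{\delta p}{2^k}\ \text{ for some }\e\in\{\pm1\}^k\Big\}.
\]

\begin{MainLem}
For all $k\ge3$ and $0<\delta<1$,
\[
\sum_{p\in\E(k,\delta)}p\log p\ \ll\ \frac{k^6\,8^k}{\delta^4},
\]
with an absolute implied constant.
\end{MainLem}

\noindent
For comparison, \eqref{eq:Weil} shows that each $p\in\E(k,\delta)$ is $O(k^24^k\delta^{-2})$, which bounds the sum by $O(k^4\,16^k\delta^{-4})$. In the other direction, $\E(k,\delta)$ contains all odd primes below $2^k$, so the sum is $\gg4^k$. Replacing $8^k$ by $(4+o(1))^k$ in Lemma B would give the conjectured range for almost all primes.

\section{Proofs}

We begin with the one step which is special to characteristic zero. It is a version of Vojta's ampleness criterion \cite{Vo}, and we include the proof because we need explicit constants and both signs of $m$. The standard facts about surfaces that we use can be found in \cite{Ha}.

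For a smooth projective curve $C$, let $e_1$ and $e_2$ be the numerical classes of $\{P\}\times C$ and $C\times\{P\}$, let $\Delta\subset C\times C$ be the diagonal, and put $\Delta':=\Delta-e_1-e_2$. If $C$ has genus $g$, then $\Delta'\cdot e_i=0$ and $\Delta'^2=-2g$, and the canonical class is $K\equiv(2g-2)(e_1+e_2)$.

\begin{lemma}\label{lem:Vojta}
Let $C$ be a smooth connected complex projective curve of genus $g\ge1$. If $B>0$ and
\[
A>\frac{gm^2}{B}+2g|m|,
\]
then any divisor on $C\times C$ numerically equivalent to $Ae_1+Be_2+m\Delta'$ is ample.
\end{lemma}

\begin{proof}
The self-intersection $2AB-2gm^2$ is positive. By the Nakai--Moishezon criterion, it remains to check that the class has positive degree on each irreducible curve $Y$. This is clear for fibres, so assume that $n_1:=Y\cdot e_1$ and $n_2:=Y\cdot e_2$ are both positive. Adjunction, together with the Riemann--Hurwitz formula for the second projection on the normalization of $Y$, gives
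\[
Y^2+(2g-2)(n_1+n_2)\ge(2g-2)n_2 .
\]
Hence $Y':=Y-n_2e_1-n_1e_2$ satisfies $-Y'^2=2n_1n_2-Y^2\le2n_1(n_2+g)$. Both $Y'$ and $\Delta'$ are orthogonal to $e_1$ and $e_2$, so the Hodge index theorem and Cauchy--Schwarz yield
\[
|Y\cdot\Delta'|=|Y'\cdot\Delta'|\le2\sqrt{gn_1(n_2+g)}\le2\sqrt{gn_1n_2}+2gn_1 .
\]
Therefore
\[
|m|\,|Y\cdot\Delta'|\le Bn_2+\Big(\frac{gm^2}B+2g|m|\Big)n_1<An_1+Bn_2 . \qedhere
\]
\end{proof}

\noindent
Before putting this to use, we deduce Theorem A from Lemma B.

\begin{proof}[Proof of Theorem A]
Patterns of length at most $2$ are covered by \eqref{eq:Weil}. Let $Y\ge3$ and $k_0\ll\log Y$. Summing Lemma B over $3\le k\le k_0$, we find that the number of primes in $(Y,2Y]$ which belong to one of the sets $\E(k,\delta)$ is
\[
\ll\frac{8^{k_0}(\log Y)^5}{\delta^4\,Y}.
\]
For $k_0=(\frac23-\eta)\log_2(2Y)$ and $\delta=Y^{-\eta/3}$, this is $\ll Y^{1-5\eta/3}(\log Y)^5\ll_\eta Y^{1-\eta}$. For $k_0=\frac23\log_2(2Y)-3\log_2\log Y$ and $\delta=(\log Y)^{-1/2}$, it is $\ll Y/\log^2Y$. Both assertions follow on summing over dyadic ranges.
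\end{proof}

\noindent
The rest of the note is devoted to Lemma B.

\begin{proof}[Proof of Lemma B]
Set
\[
N:=2^k,\qquad u:=\lceil3k/\delta\rceil,\qquad\mu:=Nu,\qquad a:=2Nu^2 .
\]
By Chebyshev's estimate, the primes below $Nu^2$ contribute $O(N^2u^4)$ to our sum, which is acceptable. Every other prime in $\E(k,\delta)$ satisfies
\begin{equation}\label{eq:Bad}
p\ge Nu^2\qquad\text{and}\qquad s\big(Nn_p(\e)-p\big)<-\delta p\ \ \text{ for some }\e
\end{equation}
with either $s=1$ or $s=-1$. We fix the sign $s$ from now on, call a prime \emph{bad} if it satisfies \eqref{eq:Bad}, and set
\[
m:=s\mu,\qquad b:=k-su .
\]
Note that $Nb+m=Nk$. None of these parameters depends on $p$ or on the pattern $\e$, which may vary with $p$.

\medskip
\noindent\emph{Step 1: the curve and the line bundle.}
Let $F$ denote $\Q$ or $\F_p$ with $p>k$. Let $C$ be the smooth projective curve over $F$ with function field
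\[
F(x)(y_1,\dots,y_k),\qquad y_i^2=x+i .
\]
For $S\subseteq\{1,\dots,k\}$ write
\[
f_S(x):=\prod_{i\in S}(x+i),\qquad y_S:=\prod_{i\in S}y_i,\qquad c_S:=\lceil|S|/2\rceil ,
\]
and let $f:=f_{\{1,\dots,k\}}$. No $f_S$ with $S\neq\emptyset$ is a square over $\overline F$, so $C$ is geometrically irreducible, and $x$ defines a Galois cover $\pi:C\to\PP^1$ with group $G=\{\pm1\}^k$. This cover has ramification index $2$ above the $k+1$ points $-1,\dots,-k,\infty$ and is unramified elsewhere. Thus the genus satisfies
\[
2g-2=N(k-3)/2 .
\]
Decomposing under $G$, we see that $H^0(C,\pi^*\OO(d))$ has the basis $x^iy_S$, $0\le i\le d-c_S$.

On $C\times C$ we use the coordinates $x,y_i$ on the first factor and $z,y_i'$ on the second. Let $L(a,b)$ be the pullback of $\OO(a,b)$ from $\PP^1\times\PP^1$, and set
\[
D:=L(a,b)\otimes\OO(m\Delta).
\]
The diagonal action of $G$ on $C\times C$ preserves $\Delta$ and lifts naturally to $D$. Define
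\[
h^i_F:=\dim_FH^i(C\times C,D)^G .
\]

The quantity $h^0_F-h^1_F+h^2_F$ is independent of $F$. Indeed, for $p>k$ the branch points stay distinct modulo $p$, so the normalization of $\PP^1_{\Z_{(p)}}$ in $\Q(C)$ is smooth and projective over $\Z_{(p)}$, with our two curves as its fibres. The cohomology of $D$ on both fibres is then computed by a single perfect complex over $\Z_{(p)}$. Since $|G|$ is invertible, the $G$-invariant part is a direct summand, and its Euler characteristic is the same on both fibres.

Now take $F=\Q$. We have $D-K\equiv Ae_1+Be_2+m\Delta'$, where
\[
A=Na+m-(2g-2)\ge\mu^2\qquad\text{and}\qquad B=Nk-(2g-2)\ge2g .
\]
Since $2g\le Nk/2\le\mu/6$, we get $gm^2/B+2g|m|\le\frac23\mu^2<A$. By Lemma \ref{lem:Vojta} the class $D-K$ is ample, so the Kodaira vanishing theorem gives $h^1_\Q=h^2_\Q=0$.

Over $\F_p$ we still have $h^2_{\F_p}=0$ by Serre duality, because $(K-D)\cdot e_1=2g-2-Nk$ is negative. It follows that
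\begin{equation}\label{eq:Euler}
h^0_{\F_p}=h^0_\Q+h^1_{\F_p}\qquad\text{for all primes }p>k .
\end{equation}

\medskip
\noindent\emph{Step 2: bad primes have extra sections.}
Let $p$ be bad, let $\e$ be as in \eqref{eq:Bad}, and take $F=\F_p$. Regard $\e$ as an element of $G$, let $\phi:C\to C$ be the Frobenius morphism, and let $\Gamma\subset C\times C$ be the graph of $\e\circ\phi$. The curve $\Gamma$ is stable under $G$, and the first projection identifies it equivariantly with $C$. We have $\Gamma\cdot e_1=1$ and $\Gamma\cdot e_2=p$.

Because $d\phi=0$, the curves $\Gamma$ and $\Delta$ meet transversally, at the fixed points of $\e\circ\phi$. An unramified point of $C$ is fixed exactly when $x\in\F_p$ and $y_i^{p-1}=\e_i$ for all $i$. By Euler's criterion, this says that $x$ is counted by $n_p(\e)$. There are at most $kN$ ramified points, so
\[
\Delta\cdot\Gamma=Nn_p(\e)+r\qquad\text{with }0\le r\le kN .
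\]
Using \eqref{eq:Bad} and $u\delta\ge3k$, we obtain
\begin{equation}\label{eq:Negative}
\frac{D\cdot\Gamma}N=a+pb+su(\Delta\cdot\Gamma)=a+kp+su\big(Nn_p(\e)-p\big)+sur\le a+k\mu-2kp .
\end{equation}

Next, $(K-D+\Gamma)\cdot e_1=2g-1-Nk$ is negative, so $H^2(C\times C,D(-\Gamma))=0$ by Serre duality. Hence the restriction map $H^1(C\times C,D)\to H^1(\Gamma,D|_\Gamma)$ is onto, and it stays onto after taking $G$-invariants. The sheaf $M:=(\pi_*D|_\Gamma)^G$ is a line bundle on $\PP^1$, and the natural map $\pi^*M\to D|_\Gamma$ is nonzero. Thus $\deg M\le(D\cdot\Gamma)/N$, and \eqref{eq:Negative} gives
\[
h^1_{\F_p}\ge\dim H^1(\PP^1,M)\ge-\deg M-1\ge2kp-a-k\mu-1 .
\]
Here $a+k\mu+1\le3Nu^2\le3p$ and $k\ge3$. Combining this with \eqref{eq:Euler}, we conclude that
\begin{equation}\label{eq:Jump}
h^0_{\F_p}\ge h^0_\Q+p\qquad\text{for every bad prime }p .
\end{equation}

\medskip
\noindent\emph{Step 3: an integer matrix.}
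We claim that there is an integer matrix $T$ with the following two properties.
\begin{itemize}
\item[(i)] For $F=\Q$, and for $F=\F_p$ with $p>k$, the kernel of $T$ over $F$ has dimension $h^0_F$.
\item[(ii)] Every minor of $T$ has absolute value at most $\exp\big(O(a\mu^2k\log k)\big)$.
\end{itemize}

By the K\"unneth formula, the $G$-invariant sections of $L(d_1,d_2)$ are the functions
\begin{equation}\label{eq:Section}
\Phi=\sum_SP_S(x,z)\,y_Sy_S',\qquad\deg_xP_S\le d_1-c_S,\quad\deg_zP_S\le d_2-c_S ,
\end{equation}
with $P_S\in F[x,z]$. For $\sigma\in G$ let $\Delta_\sigma$ be the graph of $\sigma$, and put $\sigma_S:=\prod_{i\in S}\sigma_i$. The function
\[
\tau:=\frac{z-x}{4f(x)}
\]
is a local parameter at the generic point of $\Delta_\sigma$, and the expansion of $\Phi$ there is
\begin{equation}\label{eq:Expansion}
\sum_S\sigma_S\,P_S(x,x+4f\tau)\,f_S\,w_S,\qquad\text{where}\quad w_S:=\prod_{i\in S}\Big(1+\frac{4f(x)}{x+i}\,\tau\Big)^{1/2}.
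\end{equation}
The coefficient of $v^l$ in $(1+4v)^{\pm1/2}$ is an integer of absolute value at most $4^l$. In particular $w_S^{\pm1}\in\Z[x][[\tau]]$, and the same series serve for every $F$.

By the \emph{norm} of an integer polynomial we mean the sum of the absolute values of its coefficients. The norm is submultiplicative, it is unchanged on multiplying by a power of $x$, and $f$ has norm $(k+1)!$. The coefficient of $\tau^l$ in $w_S^{\pm1}$ has degree at most $kl$ and norm at most $2^{k+l}\big(4(k+1)!\big)^l$. Set
\[
H:=\mu k\log k .
\]
Then each of $w_S^{\pm1}$ and $(x+4f\tau)^j$ with $j\le\mu$, truncated modulo $\tau^\mu$, has norm $e^{O(H)}$ and degree at most $k\mu\le a$ in $x$. We now treat the two signs separately.

\smallskip
Suppose first that $s=-1$, so that $0<b\le\mu$. An invariant section of $D$ is a function \eqref{eq:Section} with $(d_1,d_2)=(a,b)$ for which \eqref{eq:Expansion}, taken at $\sigma=1$, is divisible by $\tau^\mu$. Setting the coefficient of each $x^i\tau^l$ with $l<\mu$ equal to zero gives $O(a\mu)$ linear equations in the coefficients of the $P_S$. Let $T$ be their matrix. Its entries are integers of size $e^{O(H)}$, and its minors have order $O(a\mu)$. Since $\log(a\mu)\ll H$, each minor is at most $e^{O(a\mu H)}$ in absolute value. This proves (i) and (ii).

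\smallskip
Now suppose that $s=1$, so that $b<0$. The section $z-x$ of $L(1,1)$ has divisor $\sum_\sigma\Delta_\sigma$. Multiplication by $(z-x)^\mu$ therefore identifies the invariant sections of $D$ with the functions \eqref{eq:Section}, for $(d_1,d_2)=(a+\mu,b+\mu)$, which vanish to order at least $\mu$ along every $\Delta_\sigma$ with $\sigma\ne1$. By \eqref{eq:Expansion} and Fourier inversion on $G$, this vanishing is equivalent to
\begin{equation}\label{eq:Congruence}
P_S(x,x+4f\tau)\equiv P_\emptyset(x,x+4f\tau)\,f_S^{-1}w_S^{-1}\pmod{\tau^\mu}\qquad\text{for all }S .
\end{equation}
As $\deg_zP_S\le b+\mu<\mu$, these congruences determine every $P_S$ in terms of $P:=P_\emptyset$. Explicitly, let $q_{S,l}(x)$ be the coefficient of $\tau^l$ in $P(x,x+4f\tau)\,w_S^{-1}$, and put
\[
Q_S(x,z):=\sum_{0\le l<\mu}\frac{(4f)^{\mu-l}}{f_S}\,q_{S,l}(x)\,(z-x)^l .
\]
Then \eqref{eq:Congruence} says that $P_S=Q_S/(4f)^\mu$. The map $P\mapsto Q_S$ is a $\Z[x]$-linear map on $\Z[x,z]$, and it takes each monomial of bidegree at most $(d_1,d_2)$ to a polynomial of norm $e^{O(H)}$ and degree $O(a)$.

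Thus $h^0_F$ is the dimension of the space of $P\in F[x,z]$, of bidegree at most $(d_1,d_2)$, which satisfy the following conditions for every $S$:
\begin{itemize}
\item[(I)] $\deg_xQ_S\le d_1-c_S+k\mu$ and $\deg_zQ_S\le d_2-c_S$;
\item[(II)] $(x+i)^\mu$ divides $Q_S$ for $1\le i\le k$.
\end{itemize}
Condition (I) asks that certain coefficients of $Q_S(x,z)$ vanish, and condition (II) asks that certain coefficients of $Q_S(x-i,z)$ vanish. Let $T$ be the matrix of these equations in the coefficients of $P$, so that (i) holds. It has $O(a\mu)$ columns. The entries in its rows of type (I) are $e^{O(H)}$, and those in its rows of type (II) are $e^{O(H)}(k+1)^{O(a)}=e^{O(a\log k)}$.

By $\Z[x]$-linearity, (II) holds whenever $f^\mu$ divides $P$, and such $P$ form a subspace of codimension at most $k\mu^2$. The rows of type (II) therefore have rank at most $k\mu^2$ over $\Q$, so no nonzero minor uses more than $k\mu^2$ of them. The logarithm of the absolute value of such a minor is
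\[
\ll a\mu H+k\mu^2\cdot a\log k\ll a\mu^2k\log k .
\]
This proves (ii), and with it the claim.

\medskip
\noindent\emph{Step 4: conclusion.}
Let $\rho$ be the rank of $T$ over $\Q$, and let $W$ be a nonzero $\rho\times\rho$ minor. By (i) and \eqref{eq:Jump}, the rank of $T$ modulo a bad prime $p$ is at most $\rho-p$. The Smith normal form of the chosen submatrix then shows that $p^p$ divides $W$. From (ii) we deduce
\[
\sum_{p\text{ bad}}p\log p\le\log|W|\ll a\mu^2k\log k\ll N^3u^4k\log k\ll\frac{k^6\,8^k}{\delta^4}.
\]
Adding the contributions of the two signs $s$ completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} N.~S.~Aladov, \emph{Sur la distribution des r\'esidus quadratiques et non-quadratiques d'un nombre premier $p$ dans la suite $1,2,\dots,p-1$}, Mat. Sb. \textbf{18} (1896), 61--75.

\bibitem{Bo} E.~Bombieri, \emph{Counting points on curves over finite fields (d'apr\`es S.~A.~Stepanov)}, S\'eminaire Bourbaki 1972/73, Exp.~430, Lecture Notes in Math. \textbf{383}, Springer, 1974, 234--241.

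\bibitem{Bost} J.-B.~Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES \textbf{93} (2001), 161--221.

\bibitem{BT} A.~Buchaev and M.~Tsfasman, \emph{Quadratic residue patterns of length 4 and 5}, arXiv:2607.17418 (2026).

\bibitem{CC} D.~V.~Chudnovsky and G.~V.~Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, Number Theory (New York, 1983--84), Lecture Notes in Math. \textbf{1135}, Springer, 1985, 52--100.

\bibitem{Da1} H.~Davenport, \emph{On the distribution of quadratic residues (mod $p$)}, J. London Math. Soc. \textbf{6} (1931), 49--54.

\bibitem{Da2} H.~Davenport, \emph{On character sums in finite fields}, Acta Math. \textbf{71} (1939), 99--121.

\bibitem{GR} S.~W.~Graham and C.~J.~Ringrose, \emph{Lower bounds for least quadratic non-residues}, Analytic Number Theory (Allerton Park, 1989), Progr. Math. \textbf{85}, Birkh\"auser, 1990, 269--309.

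\bibitem{Ha} R.~Hartshorne, \emph{Algebraic Geometry}, Graduate Texts in Math. \textbf{52}, Springer, 1977.

\bibitem{Ja} E.~Jacobsthal, \emph{Anwendungen einer Formel aus der Theorie der quadratischen Reste}, Dissertation, Berlin, 1906.

\bibitem{Pe} R.~Peralta, \emph{On the distribution of quadratic residues and nonresidues modulo a prime number}, Math. Comp. \textbf{58} (1992), 433--440.

\bibitem{Vo} P.~Vojta, \emph{Mordell's conjecture over function fields}, Invent. Math. \textbf{98} (1989), 115--138.

\bibitem{We} A.~Weil, \emph{On some exponential sums}, Proc. Nat. Acad. Sci. U.S.A. \textbf{34} (1948), 204--207.

\end{thebibliography}

\end{document}
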